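\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\spec}{Sp}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

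\title{\bf Complete photonic band gaps at arbitrarily small dielectric contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}\noindent
A complete photonic band gap is an interval of frequencies at which no electromagnetic wave propagates, whatever its direction and polarization. In three dimensions, the known dielectric structures with such a gap require a large contrast, and numerical optimization has found none below a ratio of refractive indices of about $1.9$. We prove that there is no threshold. Any two distinct isotropic, non-magnetic dielectrics can be arranged periodically so that the Maxwell operator has a complete gap. When the permittivities have ratio $1+\tau$, the relative width of the gap is at least $\tau^{4+o(1)}$. Mean-zero fluctuations of a scalar permittivity generate, through their second-order (Born) correction, any weak diagonal anisotropy. We choose this anisotropy so that the Maxwell system imitates a separable operator with a gap, built from three random finite-gap potentials. The second-order error of the imitation is larger than the gap. Part of it is cancelled by a local correction, and the rest is shown to be negligible near the light sphere by a noncommutative Khintchine inequality.
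\end{abstract}

\noindent\textbf{Keywords:} Photonic crystals; Maxwell equations; spectral gaps; homogenization; Born correction; finite-gap potentials.

\medskip\noindent\textbf{MSC codes:} 35Q61, 35P05, 35B27, 34L40, 78A48.

\section{Introduction}\label{sec:intro}

This paper concerns the contrast that a periodic dielectric needs in order to forbid the propagation of light. Photonic crystals were proposed in \cite{Yab87,John87} as a means to suppress spontaneous emission and to localize light. Both applications rest on a \emph{complete band gap}, that is, a gap in the spectrum of the Maxwell operator on $\R^3$. See \cite{JJWM08,Kuc01}. Optical materials are essentially non-magnetic, so that the only design variable is a scalar permittivity $\eps(x)$, usually with two values.

A layered medium has gaps at normal incidence for every contrast. In three dimensions, the gaps attached to all directions and to both polarizations must overlap. For a fixed geometry and a bounded range of frequencies, this fails at small contrast. The diamond structure has a gap when the ratio of the refractive indices exceeds approximately $2$ \cite{HCS90}, and topology optimization has reached approximately $1.9$ \cite{Men14}. This leaves the question of whether some threshold holds for \emph{all} geometries. We show that none does.

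Our starting point is an idea of Bal \cite{Bal26}. A rapid fluctuation of zero mean leaves behind a second-order (Born) correction. This correction can be prescribed within an explicit set, which contains terms of a type absent from the fluctuation itself, and spectral properties of the corrected operator are inherited by the oscillatory one. In \cite{Bal26}, electromagnetic potentials generate in this way the mass of a Dirac operator. Here, fluctuations of a scalar permittivity generate an anisotropic one, and the anisotropy is used to make Bragg reflection independent of the polarization.

The anisotropic medium is modeled on a separable operator, whose spectrum is $\Sigma+\Sigma+\Sigma$ for a one-dimensional spectrum $\Sigma$. If the bands of $\Sigma$ are narrow and located near $h\Z$, the sum has gaps of size comparable to $h$. We show that a random potential with spectrum $\Sigma$ has amplitude at most $\eta=h^{1/2-\delta}$, for any fixed $\delta>0$. The difficulty is that a non-magnetic medium reproduces the separable operator only to first order. The discrepancy is a second Born term, of size $\eta^2\gg h$. We compute it, cancel its non-oscillatory part by a change of the permittivity, and use the independence of the three potentials to control the remainder.

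\medskip\noindent{\bf Related work and outline.} Gaps were obtained rigorously for two-dimensional crystals of high contrast in \cite{FKu96}, and for the three-dimensional Maxwell operator with suitable piecewise constant coefficients in \cite{Fil03}. High-contrast dielectrics are homogenized in \cite{CC15,BBF17}. At low contrast, superpositions of many gratings were proposed in \cite{Mai22}, where a strong suppression of emission is observed numerically. To our knowledge, no complete gap has been established in that regime. For scalar Schr\"odinger operators, separation of variables is exact, and sums of thin one-dimensional spectra \cite{Avi09} produce gaps in any dimension \cite{DFG19}. Our separable model is the Witten Laplacian \cite{Wit82} of a product. The effective tensors of section~\ref{sec:hom} are classical \cite{BLP78,MT97,All02}. We use the theory of finite-gap potentials \cite{DMN76,MvM75,MO75,GH03,SY95}. The diagonal Green function is employed in the spirit of \cite{KV19}, and Lemma~\ref{lem:odd} is a variant of the estimate of the $A$-amplitude in \cite{Sim99}.

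The results are stated in section~\ref{sec:setting}, and two consequences are drawn in section~\ref{sec:appl}. Section~\ref{sec:hom} passes from anisotropic to two-phase media, and section~\ref{sec:maxwell} compares the Maxwell operator with the separable model. Sections~\ref{sec:1d} and~\ref{sec:cross} construct the one-dimensional profiles.

\section{Setting and main results}\label{sec:setting}

We state the main theorem first, and then the two results from which it is derived.

\paragraph{Notation.} The norm $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. For a random variable, $\|X\|_p=(\EE|X|^p)^{1/p}$. We write $a\lesssim b$ for $a\le Cb$. Constants may depend on the exponents $\delta$ and $p$ below, but never on the small parameter $h$.

\medskip\noindent\textbf{(i) Two-phase crystals.} Let $\eps(x)$ be a real symmetric $3\times3$ matrix, measurable in $x\in\R^3$, bounded and uniformly positive. With magnetic permeability $1$, time-harmonic fields of frequency $\omega$ solve
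\begin{equation}\label{eq:maxwell}
\curl\curl E=\lambda\,\eps E,\qquad\lambda=\omega^2 .
\end{equation}
The Maxwell operator $\cM_\eps=\eps^{-1}\curl\curl$ is the self-adjoint operator on $L^2(\R^3,\eps\,dx;\C^3)$ defined by the form $\|\curl E\|^2$. We say that $\eps$ has \emph{period} $\Lambda$ if it is $\Lambda\Z^3$-periodic. In that case, $\lambda>0$ belongs to $\spec\cM_\eps$ if and only if \eqref{eq:maxwell} has a non-zero \emph{Bloch wave}, i.e., a locally square integrable solution with $e^{-ik\cdot x}E$ periodic for some $k\in\R^3$ \cite{Kuc01}. We say that $\eps$ has a \emph{complete gap of relative size $\gamma\in(0,1)$} if
\[
\spec\cM_\eps\cap[(1-\gamma)\lambda_0,(1+\gamma)\lambda_0]=\emptyset\qquad\text{for some }\lambda_0>0 .
\]
By a dilation, $\lambda_0$ can be given any value.

\begin{theorem}[No contrast threshold]\label{thm:main}
For every $\kappa>0$ there is $c_\kappa>0$ with the following property. Let $0<\eps_-<\eps_+$ and $\tau=\min(1,\eps_+/\eps_--1)$. There is a periodic set $\Omega\subset\R^3$, made of finitely many boxes per period cell, such that the scalar permittivity equal to $\eps_+$ on $\Omega$ and to $\eps_-$ outside $\Omega$ has a complete gap of relative size $c_\kappa\tau^{4+\kappa}$. The same gap is achieved by a smooth periodic scalar permittivity with values in $(\eps_-,\eps_+)$.
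\end{theorem}
\noindent The period, measured in wavelengths, is bounded by a power of $1/\tau$. The construction is probabilistic and gives no lower bound on the size of the smallest features of $\Omega$. We make no claim that the exponent $4$ is optimal.

\medskip\noindent\textbf{(ii) Weakly anisotropic crystals.} Fix $\delta\in(0,\frac1{200}]$. For a large integer $n$, let
\begin{equation}\label{eq:param}
h=\frac1{n+\frac12},\qquad N=2n,\qquad\eta=h^{1/2-\delta},\qquad w=h^{1/10}.
\end{equation}
These parameters are, respectively, the scale of the gap, the number of one-dimensional gaps, the amplitude of the medium, and the thickness of a shell around the light sphere $|k|=1$. They satisfy $h\le\eta^2$ and $\eta\le w^4$.

\begin{theorem}[Anisotropic crystals]\label{thm:aniso}
For $n$ large, there is a smooth diagonal tensor $\eps$, of period at most $2h^{-6}$, such that $\|\eps-I\|_\infty\lesssim\eta$ and $\spec\cM_\eps\cap[1-\frac h{10},1+\frac h{10}]=\emptyset$.
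\end{theorem}
\noindent The tensor is explicit in terms of three functions $m_i=m_i(x_i)$ of one variable. With $m=(m_1,m_2,m_3)$, it is $\eps=I-U$, where
\begin{equation}\label{eq:U}
U=\cV-\diag\bigl((m_i')^2\bigr),\qquad\cV=\diag\bigl(|m|^2+\dive m-2m_i'\bigr).
\end{equation}
The part of $U$ linear in $m$ is $\sum_im_i'\,(I-2e_i\otimes e_i)$. Each family of layers thus acts on the electric field by the mirror reflection in its own plane, and these three reflections commute. The term $(m_i')^2$ compensates the non-oscillatory part of the second Born term.

\medskip\noindent\textbf{(iii) One-dimensional profiles.} We call a set $\Sigma=[0,\infty)\setminus\bigcup_{j=1}^N(\alpha_j,\beta_j)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
|\alpha_j-(j-\tfrac9{10})h|\le\tfrac h{100},\qquad|\beta_j-jh|\le\tfrac h{100},\qquad1\le j\le N .
\end{equation}
Its gaps lie in $(0,3)$ and have length at most $\theta h$, with $\theta=0.92$. Its elements below $1.4$ lie in $h\Z+[-0.01h,0.11h]$. Since $1\in h\Z+\frac h2$,
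\begin{equation}\label{eq:sum}
\dist(1,\Sigma+\Sigma+\Sigma)\ge0.17\,h .
\end{equation}
Closeness to the light sphere is measured by the Fourier multiplier $A$ on $L^2(\R^3)$ with symbol
\[
A(k)=\bigl(1+w^{-2}(|k|^2-1)^2\bigr)^{-1/2},\qquad\text{so that}\qquad\|A^{-1}u\|^2=\|u\|^2+w^{-2}\|(\Delta+1)u\|^2 .
\]

\begin{proposition}[Profiles]\label{prop:profiles}
For $n$ large, there are an admissible set $\Sigma$ and smooth real functions $m_1,m_2,m_3$ on $\R$, with a common period $\Lambda\le2h^{-6}$, such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*,nosep]
\item the operators $-\partial^2+m_i^2\pm m_i'$ on $L^2(\R)$ have their spectra in $\Sigma$;
\item $\|m_i\|_{C^4}\le\eta$;
\item for $i\ne j$, multiplication by $\Phi_{ij}(x)=m_i(x_i)\,m_j'(x_j)$ satisfies $\|A\Phi_{ij}A\|\lesssim\eta^2w^{1/5}$.
\end{enumerate}
\end{proposition}
\noindent Part (b) says that the $N\approx2/h$ gaps, each of size about $h$, contribute to the amplitude like independent terms. In (c), the trivial bound is $\eta^2$, and the factor $w^{1/5}$ brings it below $h$.

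\section{Applications}\label{sec:appl}

Both statements of this section follow from one observation. Let $\eps$ and $\tilde\eps$ be scalar, and let $K=\eps^{-1/2}\curl\curl\eps^{-1/2}$, which is unitarily equivalent to $\cM_\eps$. Since $\curl\curl-\lambda\tilde\eps=\eps^{1/2}\bigl(K-\lambda-\lambda(\tilde\eps/\eps-1)\bigr)\eps^{1/2}$,
\begin{equation}\label{eq:pert}
\lambda\,\|\tilde\eps/\eps-1\|_\infty<\dist(\lambda,\spec\cM_\eps)\quad\Longrightarrow\quad\lambda\notin\spec\cM_{\tilde\eps}.
\end{equation}

\begin{corollary}[Order of the largest gap]
For $\tau\le1$, let $\gamma_*(\tau)$ be the supremum of the relative sizes of complete gaps of scalar permittivities with values in $[1,1+\tau]$. Then $c_\kappa\tau^{4+\kappa}\le\gamma_*(\tau)\le\tau$.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}. The constant $\tilde\eps=1$ has spectrum $[0,\infty)$, so that \eqref{eq:pert} gives $\dist(\lambda,\spec\cM_\eps)\le\lambda\tau/(1+\tau)$ for all $\lambda>0$.
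\end{proof}
\noindent The last inequality holds for every $\tau>0$. It shows that the positive spectrum accumulates at $0$ and at $\infty$, so that the gap of Theorem~\ref{thm:main} has spectrum on both sides.

\begin{corollary}[Disordered crystals]
Let $\eps$ and $\gamma=c_\kappa\tau^{4+\kappa}$ be as in Theorem~\ref{thm:main}. Every measurable scalar $\tilde\eps$, periodic or not, with $\|\tilde\eps/\eps-1\|_\infty\le\gamma/4$ has a complete gap of relative size $\gamma/2$.
\end{corollary}
\noindent This is immediate from \eqref{eq:pert}. We also note that the results of \cite{FK97} on the localization of light assume a periodic background with a gap. Theorem~\ref{thm:main} provides such backgrounds at every contrast.

\section{Attainable corrections and homogenization}\label{sec:hom}

Here we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:aniso}. We use H-convergence of uniformly bounded and uniformly positive symmetric tensors \cite{MT97}, \cite[Ch.~1]{All02}. It is a local notion, it is implied by almost everywhere convergence, and a smooth locally periodic coefficient H-converges to the tensor given by its cell problems. If $\eps_\nu$ H-converges to $\eps$, then on every ball and for every $\xi\in\R^3$ there are functions $w_\nu$ with
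\begin{equation}\label{eq:test}
\nabla w_\nu\rightharpoonup\xi,\qquad\eps_\nu\nabla w_\nu\rightharpoonup\eps\xi\quad\text{in }L^2,\qquad\dive(\eps_\nu\nabla w_\nu)=\dive(\eps\xi).
\end{equation}

\begin{lemma}[Attainable tensors]\label{lem:attain}
Let $\eps=\diag(\eps_i)$ be smooth, of period $\Lambda$, with $\|\eps-I\|_\infty\le t\le\frac1{100}$. Then $\eps$ is the H-limit of smooth scalar functions $\eps_\nu$ of period $\Lambda$ with $\|\eps_\nu-1\|_\infty\lesssim\sqrt t$.
\end{lemma}
\begin{proof}
Let $a=1+2t$ and $b_i=(1-\eps_i^2/a^2)^{1/2}$, which is smooth and satisfies $0<b_i\le\sqrt{6t}$. For $\nu\in\N$, set
\[
\eps_\nu(x)=a\prod_{i=1}^3\bigl(1+b_i(x)\cos(2\pi\nu x_i/\Lambda)\bigr).
\]
The cell problem in direction $i$ is solved by a function of the $i$-th fast variable alone. The effective tensor is therefore diagonal, and its $i$-th entry is $a$ times the harmonic mean of the $i$-th factor, that is, $a(1-b_i^2)^{1/2}=\eps_i$.
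\end{proof}
\noindent To second order, the fluctuation adds the Born correction $-\frac a2\sum_ib_i^2\,e_i\otimes e_i$ to the mean $aI$. As for definite symbols in \cite[Theorem~2.2]{Bal26}, the correction has a sign. This restriction is harmless because the mean is free.

\begin{lemma}[Transfer of gaps]\label{lem:transfer}
Let $\eps_\nu$ H-converge to $\eps$, all with period $\Lambda$. A compact interval in $(0,\infty)$ that does not meet $\spec\cM_\eps$ does not meet $\spec\cM_{\eps_\nu}$ for $\nu$ large.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are Bloch waves $E_\nu$ for $\eps_\nu$, normalized in $L^2$ of the period cell, with $\lambda_\nu\to\lambda$ in the interval and quasimomenta $k_\nu\to k$. The fields $B_\nu=\curl E_\nu$ satisfy $\dive B_\nu=0$ and $\curl B_\nu=\lambda_\nu\eps_\nu E_\nu$. On the cell, $\int|B_\nu|^2=\lambda_\nu\int\eps_\nu E_\nu\cdot\bar E_\nu$ is bounded above and below. Hence $B_\nu$ is bounded in $H^1_{\rm loc}$, and we may assume that $B_\nu\to B\ne0$ strongly, while $E_\nu\rightharpoonup E$ and $\eps_\nu E_\nu\rightharpoonup D$ weakly, in $L^2_{\rm loc}$.

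Since $\curl E_\nu$ is bounded and $\dive(\eps_\nu E_\nu)=0$, the div--curl lemma and \eqref{eq:test} apply to both sides of $E_\nu\cdot\eps_\nu\nabla w_\nu=\eps_\nu E_\nu\cdot\nabla w_\nu$. They give $E\cdot\eps\xi=D\cdot\xi$, so that $D=\eps E$. Thus $\curl E=B$ and $\curl B=\lambda\eps E$, and $E$ is a non-zero Bloch wave for $\eps$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta$ with $4/(1-2\delta)\le4+\kappa$. By Theorem~\ref{thm:aniso} and Lemmas~\ref{lem:attain} and~\ref{lem:transfer}, for every large $n$ there is a smooth periodic scalar $\eps^\sharp$, with $\|\eps^\sharp-1\|_\infty\le Ch^{1/4-\delta/2}$, that has a complete gap of relative size $h/10$. Take the smallest such $n$ with $Ch^{1/4-\delta/2}<\tau/3$. Then $h\gtrsim\tau^{4+\kappa}$. The function $\frac12(\eps_-+\eps_+)\eps^\sharp$ takes its values in $(\eps_-,\eps_+)$ and has a gap of the same relative size. This proves the last statement.

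We approximate this function uniformly by one that is constant on the cubes of a fine grid, with values in $(\eps_-,\eps_+)$. The gap persists by Lemma~\ref{lem:transfer}. Now consider a cubic array of cubes of permittivity $\eps_+$ in a matrix of permittivity $\eps_-$. Its effective tensor is scalar by cubic symmetry, and varies continuously from $\eps_-$ to $\eps_+$ with the side of the inclusions. We fill each cube of the grid with a fine array having the required effective value. As the arrays are refined, the resulting two-phase media H-converge to the piecewise constant one, and Lemma~\ref{lem:transfer} applies once more.
\end{proof}

\section{Comparison with a separable operator}\label{sec:maxwell}

Assuming Proposition~\ref{prop:profiles}, we prove Theorem~\ref{thm:aniso} for the tensor $\eps=I-U$ of \eqref{eq:U}. By (b), $\|U\|_{C^3}+\|\cV\|_{C^3}\lesssim\eta$.

\paragraph{The separable operator.} Let $D_j=\partial_j-m_j(x_j)$ and $\cD=(D_1,D_2,D_3)=\nabla-m$. Then $D_j^*D_j=-\partial_j^2+m_j^2+m_j'$ and $D_jD_j^*=-\partial_j^2+m_j^2-m_j'$. On functions and on vector fields, respectively, define
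\[
\cH_0=\sum_jD_j^*D_j,\qquad\cH_1=\diag\Bigl(D_iD_i^*+\sum_{j\ne i}D_j^*D_j\Bigr)=-\Delta+\cV .
\]
Operators with different indices commute. Therefore
\begin{equation}\label{eq:inter}
\cH_1\cD=\cD\cH_0,\qquad\cD\times\cD=0 .
\end{equation}
By (a), the spectra of $\cH_0$ and $\cH_1$ lie in $\Sigma+\Sigma+\Sigma$. Fix $\lambda$ with $|\lambda-1|\le h/10$. By \eqref{eq:sum}, both resolvents at $\lambda$ have norm $O(h^{-1})$. For $u=(\cH_1-\lambda)^{-1}f$, the equation gives $\|(\Delta+1)u\|\lesssim\eta h^{-1}\|f\|$. Since $\eta\le w$, it follows that $\|A^{-1}u\|\lesssim h^{-1}\|f\|$. By duality,
\begin{equation}\label{eq:res}
\|(\cH_1-\lambda)^{-1}f\|\lesssim h^{-1}\|Af\| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:aniso}]
Suppose that \eqref{eq:maxwell} has a Bloch wave at $\lambda$. It is smooth, by elliptic regularity. Multiplying it by a slowly varying cutoff and normalizing, we obtain $E\in C_c^\infty(\R^3;\C^3)$ with
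\[
\|E\|=1,\qquad J:=\curl\curl E-\lambda\eps E,\qquad\|J\|_{H^3}\le h^2 .
\]
Below, $O(\cdot)$ refers to the $L^2$ norm.

\emph{Step 1: the field is concentrated near the light sphere.} Let $\rho=\dive E$. Taking the divergence of the equation, and using $\curl\curl=-\Delta+\nabla\dive$, we find
\begin{equation}\label{eq:two}
\rho=\dive(UE)-\lambda^{-1}\dive J,\qquad(-\Delta-\lambda)E=J-\lambda UE-\nabla\rho .
\end{equation}
Hence $\|(\Delta+1)E\|_{H^1}\lesssim\eta\|E\|_{H^3}+h^2$. Since $\|E\|_{H^3}\lesssim\|(\Delta+1)E\|_{H^1}+\|E\|$, we conclude that
\begin{equation}\label{eq:apriori}
\|E\|_{H^3}\lesssim1,\qquad\|(\Delta+1)E\|_{H^1}+\|\rho\|\lesssim\eta,\qquad\|A^{-1}E\|_{H^1}\lesssim1 .
\end{equation}
The part of $U$ linear in $m$ is $\diag(\dive m-2m_j')$. Inserting it in \eqref{eq:two}, and noting that $(\dive m)\rho=O(\eta^2)$, we get
\begin{equation}\label{eq:rho}
\rho=-\sum_j\bigl(m_j''E_j+2m_j'\partial_jE_j\bigr)+O(\eta^2).
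\end{equation}

\emph{Step 2: the second Born term.} Since $\nabla\rho=\cD\rho+m\rho$, the second equation in \eqref{eq:two} reads
\begin{equation}\label{eq:H1E}
(\cH_1-\lambda)E=-\cD\rho-R,\qquad R=m\rho-(\cV-U)E+(\lambda-1)UE-J .
\end{equation}
We have $\cV-U=\diag((m_i')^2)$ and $\frac12[\Delta,m_i^2]=m_im_i''+(m_i')^2+2m_im_i'\partial_i$. With \eqref{eq:rho} and $h\le\eta^2$, this gives
\begin{equation}\label{eq:R}
R_i=-\tfrac12[\Delta,m_i^2]E_i-\sum_{j\ne i}\bigl(\partial_j(\Phi_{ij}E_j)+\Phi_{ij}\partial_jE_j\bigr)+O(\eta^3).
\end{equation}
The correction $(m_i')^2$ in \eqref{eq:U} is precisely what turns the terms with $j=i$ into a commutator. In particular, $\|R\|\lesssim\eta^2$.

\emph{Step 3: the Born term is small near the light sphere.} Since $\|A(\Delta+1)\|\le w$,
\[
\|A[\Delta,m_i^2]E_i\|\le w\|m_i^2E_i\|+\|m_i^2(\Delta+1)E_i\|\lesssim w\eta^2+\eta^3 .
\]
By (c) and \eqref{eq:apriori}, $\|A\Phi_{ij}E_j\|+\|A\Phi_{ij}\partial_jE_j\|\lesssim\eta^2w^{1/5}$. Moreover $|k|A(k)\lesssim A(k)+w$, so that
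\[
\|A\partial_j(\Phi_{ij}E_j)\|\lesssim\|A\Phi_{ij}E_j\|+w\|\Phi_{ij}E_j\|\lesssim\eta^2w^{1/5}.
\]
Altogether, $\|AR\|\lesssim\eta^2w^{1/5}$. By \eqref{eq:res}, the field $Y=(\cH_1-\lambda)^{-1}R$ satisfies
\[
\|Y\|\lesssim h^{-1}\eta^2w^{1/5}=h^{1/50-2\delta}\le h^{1/100}.
\]
As $\|\Delta Y\|\lesssim\|Y\|+\|R\|$, the same bound holds for $\|Y\|_{H^1}$.

\emph{Conclusion.} By \eqref{eq:inter} and \eqref{eq:H1E}, $E=-\cD(\cH_0-\lambda)^{-1}\rho-Y$, and hence $\cD\times E=-\cD\times Y$. Therefore $\|\curl E\|\lesssim\eta+h^{1/100}$. On the other hand, $\|\curl E\|^2=\lambda\langle\eps E,E\rangle+\langle J,E\rangle$ tends to $1$ as $h\to0$. These two statements are incompatible for $h$ small, uniformly in $\lambda$.
\end{proof}

\section{Random finite-gap potentials}\label{sec:1d}

We now construct a probability space of profiles that satisfy part (a) of Proposition~\ref{prop:profiles}, and show that part (b) holds with probability tending to $1$. In this section and the next, $x$ is a real variable unless it is stated to lie in $\R^3$.

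\paragraph{The isospectral torus.} Let $\Sigma$ be admissible. The torus $\cT$ consists of the data $(\mu_j,\sigma_j)_{1\le j\le N}$ with $\mu_j\in[\alpha_j,\beta_j]$ and $\sigma_j=\pm1$, the two signs being identified at the endpoints. It carries the Dubrovin flow
\begin{equation}\label{eq:dub}
\mu_j'=\sigma_jr_j,\qquad r_j=\frac{2\,|\Pi(\mu_j)|^{1/2}}{\prod_{i\ne j}|\mu_j-\mu_i|},\qquad\Pi(z)=z\prod_{j}(z-\alpha_j)(z-\beta_j),
\end{equation}
in which each point travels around its circle. Define, with branches such that each factor of $P$ tends to $1$ at infinity,
\[
V=\sum_j(\alpha_j+\beta_j-2\mu_j),\qquad P(z)=\prod_j\frac{z-\mu_j}{\sqrt{(z-\alpha_j)(z-\beta_j)}} .
\]
We use the following classical facts \cite{DMN76,MvM75,MO75,SY95}, \cite[Ch.~1]{GH03}.
\begin{enumerate}[label=\textup{[F\arabic*]},leftmargin=*]
\item Along every orbit, $V(x)$ is smooth, $-\partial^2+V$ has spectrum $\Sigma$, and the diagonal of its resolvent kernel is $G(x,z)=P(x,z)/(2\sqrt{-z})$.
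\item There is a conformal map $\Theta_\Sigma$ from the upper half-plane onto the first quadrant with $N$ vertical slits, based at points $0<p_1<\dots<p_N$, such that $\Theta_\Sigma(0)=0$, $\Theta_\Sigma(z)\sim\sqrt z$ at infinity, and the $j$-th gap is mapped onto the $j$-th slit. Its derivative is $P(z)/(2\sqrt z)$ for a particular choice of the $\mu_j$. On $\Sigma$, $\Theta_\Sigma/\pi$ is the integrated density of states. Every such slit quadrant arises from a set with $N$ gaps. If all $p_j$ belong to $(\pi/\Lambda)\Z$, all orbits of \eqref{eq:dub} have period $\Lambda$.
\end{enumerate}
We equip $\cT$ with the probability measure proportional to $\prod_{i<j}|\mu_i-\mu_j|\prod_j|\Pi(\mu_j)|^{-1/2}d\mu_j$, the signs $\sigma_j$ being independent, uniform, and independent of $\mu$. This is the Haar measure. It is invariant under \eqref{eq:dub}, because the product of its density with $r_j$ does not depend on $\mu_j$.

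Let $g=\partial_x\log P$. The Green function satisfies the standard identity $2GG''-(G')^2=4(V-z)G^2-1$. For $z$ outside the closed gaps, we thus have
\begin{equation}\label{eq:id}
g(z)=\sum_j\frac{\sigma_jr_j}{\mu_j-z},\qquad4V=4z\bigl(1-P(z)^{-2}\bigr)+2g'(z)+g(z)^2 ,
\end{equation}
where primes are derivatives in $x$. The profile is
\begin{equation}\label{eq:m}
m:=\tfrac12g(0)=\frac12\sum_j\frac{\sigma_jc_j}{\sqrt{\mu_j}},\qquad c_j:=\frac{r_j}{\sqrt{\mu_j}} .
\end{equation}
At $z=0$, \eqref{eq:id} reads $V=m'+m^2$. With $D=\partial-m$, the operator $D^*D=-\partial^2+V$ has spectrum $\Sigma$, and $DD^*$ has the same spectrum away from $0\in\Sigma$. Hence (a) holds at every point of $\cT$.

Finally, let $\xi(t)$ equal $\frac12$ on $(\alpha_j,\mu_j)$, $-\frac12$ on $(\mu_j,\beta_j)$, and $0$ outside the gaps. Then
\begin{equation}\label{eq:xi}
\log P(z)=\int\frac{\xi(t)\,dt}{t-z},\qquad\text{and we set}\quad\Gamma(z):=|P(z)|^{-1}.
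\end{equation}

\begin{lemma}[Periodicity]\label{lem:per}
For $n$ large, there is an admissible $\Sigma$ whose orbits have a common period $\Lambda\in[\frac12h^{-6},2h^{-6}]$.
\end{lemma}
\begin{proof}
Let $\Sigma_0$ be the set with gaps $((j-\frac9{10})h,jh)$, with map $\Theta_0$ and slit bases $p_j$, and put $p_0=0$. On the central half of each bounded band, the distance to the gaps is at least $h/40$, so that $|P|\ge h/120$ by \eqref{eq:xi}. By [F2], $p_{j+1}-p_j\gtrsim h^2$.

Let $\tilde p_j$ be a point of $\pi h^6\Z$ nearest to $p_j$. Let $\phi$ be the piecewise linear function with $\phi(p_j)=\tilde p_j$ and slope $1$ beyond $p_N$. The map $F(a+ib)=\phi(a)+ib$ is $K$-quasiconformal with $K=1+O(h^4)$, and sends the slit quadrant to one with bases $\tilde p_j$. Let $\Theta_1$ be the conformal map from the upper half-plane onto the latter, fixing $0$ and $\infty$, with $\Theta_1(4)=F(\Theta_0(4))$. Extended by reflection, $f=\Theta_1^{-1}\circ F\circ\Theta_0$ is a $K$-quasiconformal map of the sphere that fixes $0$, $4$ and $\infty$. By Teichm\"uller's theorem \cite[Ch.~III]{Ahl06}, the hyperbolic distance between $t$ and $f(t)$ in $\C\setminus\{0,4\}$ is $O(\log K)$. Hence $|f(t)-t|\lesssim h^4$ on $[0,3]$, and $\Sigma=f(\Sigma_0)$ is admissible.

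By [F2], $\Theta_1=c\,\Theta_\Sigma$ for some $c>0$, and the orbits for $\Sigma$ have period $ch^{-6}$. For admissible sets, $|V|\le N\theta h\le2$. Comparing densities of states with those of constant potentials, we see that $\Theta_0(4)$ and $\Theta_\Sigma(4)$ lie in $[\sqrt2,\sqrt6]$. Therefore $\frac12\le c\le2$.
\end{proof}

\paragraph{Deterministic bounds.} From now on, $\Sigma$ and $\Lambda$ are those of Lemma~\ref{lem:per}.

\begin{lemma}\label{lem:det}
Let $h\le s\le1$, $z=t_0+is$ with $t_0\in[0,3]$, and $I=\{j:|\mu_j-t_0|\le s\}$. With absolute constants, at every point of $\cT$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,nosep]
\item $c_j\le Ch\,(s/h)^\theta\,\Gamma(z)$ for $j\in I$;
\item $\sum_{j\in I}r_j\le Cs\,|z|^{1/2}\,\Gamma(z)$;
\item $\Gamma(-u)\le C(s/u)^{\theta/2}\,\Gamma(is)$ for $h\le u\le s$.
\end{enumerate}
Moreover $\|m^{(k)}\|_\infty\le C_k$ for every $k\ge0$.
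\end{lemma}
\begin{proof}
By \eqref{eq:xi}, $\Gamma(z_1)$ and $\Gamma(z_2)$ are comparable whenever $|z_1-z_2|\le2s$ and both points are at distance at least $s$ from $[0,\infty)$.

(i) We may thus take $t_0=\mu_j$. By \eqref{eq:dub},
\[
c_j=2\sqrt{(\mu_j-\alpha_j)(\beta_j-\mu_j)}\,\exp\Bigl(-\int_{t\notin(\alpha_j,\beta_j)}\frac{\xi(t)\,dt}{t-\mu_j}\Bigr),
\]
and the factor in front of the exponential is at most $h$. The $j$-th gap contributes $O(1)$ to $\log\Gamma(z)$. On the other gaps, the kernels $1/(t-\mu_j)$ and $\Re\,1/(t-z)$ differ in modulus by $\psi(|t-\mu_j|)$, where $\psi(y)=s^2/(y(y^2+s^2))$ is decreasing. The gaps with indices $j\pm l$ have length at most $\theta h$ and lie at distance at least $(l-\theta)h$ from $\mu_j$. Since $|\xi|\le\frac12$, the exponent exceeds $\log\Gamma(z)$ by at most
\[
C+\theta h\sum_{l\ge1}\psi((l-\theta)h)\le C+\theta\log(s/h).
\]

(ii) The function $-1/G$ maps the upper half-plane into itself, and its representing measure has mass $r_j$ at $\mu_j$. Hence $\sum_jr_js/|\mu_j-z|^2\le|G(z)|^{-1}=2|z|^{1/2}\Gamma(z)$.

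(iii) The function $\frac1{t+u}-\frac1{t+s}$ is positive and decreasing for $t\ge0$, and the $j$-th gap lies in $[(j-1)h,\infty)$. Therefore $\log\Gamma(-u)-\log\Gamma(-s)\le\frac\theta2(\log(s/u)+1)$. Finally, $\Gamma(-s)$ and $\Gamma(is)$ are comparable.

For the last statement, consider $Z=\log P$ on the circle $|z|=4$. It is bounded by \eqref{eq:xi}. By (ii) with $s=1$, $\sum_jr_j\le C$, so that $Z'=g$ is bounded as well. Expanding $P$ at infinity and using \eqref{eq:id}, we have
\[
V=\frac1{\pi i}\oint_{|z|=4}Z\,dz,\qquad Z''=2V-2z(1-e^{-2Z})-\tfrac12(Z')^2 .
\]
By induction, all $x$-derivatives of $Z$ and $V$ are bounded uniformly in $h$. At an extremum of $m$, $m^2=V\le2$. The equation $m'=V-m^2$ then bounds all derivatives of $m$.
\end{proof}

\paragraph{Moment bounds.} The bound on $c_j$ obtained from Lemma~\ref{lem:det}(i) with $s=1$ is too weak for our purpose. Stationarity and the randomness of the signs allow us to take $s$ almost as small as $h$.

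\begin{lemma}\label{lem:mom}
Let $\delta'\in(0,1)$ and $p\ge4$. For $n$ large, $\|c_j\|_p\lesssim h^{1-\delta'}$ for all $j$.
\end{lemma}
\begin{proof}
Let $s=h^{1-\delta'}$, let $z_l=ls+is$ for $0\le l\le3/s$, and set $X=\max_l\|\Gamma(z_l)\|_p$, which is finite. We show that $X\le2$. The lemma then follows from Lemma~\ref{lem:det}(i), applied at the point $z_l$ closest to $\beta_j$.

\emph{Step 1: the variance of $g$.} Given $\mu$, the conditional expectation of $|g(z)|^2$ is $v(z)=\sum_jr_j^2/|\mu_j-z|^2$. By Lemma~\ref{lem:det}(i)--(ii),
\[
\sum_{|\mu_j-ls|\le s}r_j^2\le Chs\,(s/h)^\theta\,|z_l|\,\Gamma(z_l)^2 .
\]
Let $z=z_{l_0}$. Since $|z_l|\le|z|+s|l-l_0|$ and $|z|\ge s$, Minkowski's inequality gives
\begin{equation}\label{eq:var}
\|v(z)\|_{p/2}\le C\,\frac hs\Bigl(\frac sh\Bigr)^\theta X^2\sum_l\frac{|z|+s|l-l_0|}{(1+|l-l_0|)^2}\le C\,\epsilon_h\,|z|\,X^2,\qquad\epsilon_h:=\Bigl(\frac hs\Bigr)^{1-\theta}\log\frac1h .
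\end{equation}
Note that $\epsilon_h\to0$, because $\theta<1$.

\emph{Step 2: integration by parts.} Let $u=s/K$, for a constant $K\ge1$ to be chosen, and mark with a tilde the quantities evaluated at $-u$. Subtracting the two instances of \eqref{eq:id} eliminates $V$:
\[
4zP^{-2}=4z+4u-4u\tilde P^{-2}+2(g'-\tilde g')+g^2-\tilde g^2 .
\]
We multiply by $\Xi=P^2|P|^{-p}$ and take expectations. We have $|\Xi|=\Gamma^{p-2}$ and $|\Xi'|\le(p+2)|g|\,|\Xi|$. By stationarity, $\EE[(g'-\tilde g')\Xi]=-\EE[(g-\tilde g)\Xi']$. Hence
\[
4|z|\,\EE\,\Gamma^p\le\EE\Bigl[\bigl(8|z|+4u\tilde\Gamma^2+C_p(|g|^2+|\tilde g|^2)\bigr)\Gamma^{p-2}\Bigr].
\]
Since $\Gamma$ depends only on $\mu$, we may replace $|g|^2$ and $|\tilde g|^2$ by $v(z)$ and $v(-u)$. H\"older's inequality then gives
\[
4|z|\,\|\Gamma(z)\|_p^2\le8|z|+4u\|\Gamma(-u)\|_p^2+C_p\|v(z)+v(-u)\|_{p/2}.
\]

\emph{Step 3: conclusion.} By Lemma~\ref{lem:det}(iii), $u\|\Gamma(-u)\|_p^2\le CsK^{\theta-1}X^2$ with an absolute constant $C$. Moreover $v(-u)\le K^2v(is)$. We use \eqref{eq:var} at $z$ and at $z_0=is$, divide by $4|z|\ge4s$, and maximize over $l_0$, to obtain
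\[
X^2\le2+CK^{\theta-1}X^2+C_pK^2\epsilon_hX^2 .
\]
Choosing first $K$ large and then $h$ small, we get $X^2\le4$.
\end{proof}

\begin{lemma}\label{lem:sup}
The probability that $\|m\|_{C^4(\R)}\le\eta$ tends to $1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
We apply Khintchine's inequality to \eqref{eq:m}, conditionally on $\mu$. Since $\mu_j\gtrsim jh$, Lemma~\ref{lem:mom} with $\delta'=\delta/4$ gives, for every fixed $p$ and every $x$,
\[
\|m(x)\|_p^2\lesssim\sum_j\frac{\|c_j\|_p^2}{jh}\lesssim h^{1-\delta/2}\log\frac1h .
\]
Thus $\PP(|m(x)|>h^{1/2-\delta/2})\lesssim h^{p\delta/5}$. A net of mesh $h$ in one period has $O(h^{-7})$ points, and $|m'|\le C_1$. Taking $p$ large, we find that $\|m\|_\infty\le2h^{1/2-\delta/2}$ with probability tending to $1$. On this event, the interpolation inequality $\|m^{(k)}\|_\infty\le C_q\|m\|_\infty^{1-k/q}\|m^{(q)}\|_\infty^{k/q}$, with $q$ large in terms of $\delta$, and the last statement of Lemma~\ref{lem:det} give the claim.
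\end{proof}

\section{Cross terms near the light sphere}\label{sec:cross}

It remains to prove part (c) of Proposition~\ref{prop:profiles}. We first show that, on intervals of length about $1/w$, the odd part of the potential around any point is close to a trigonometric sum with independent signs. For $t\in\R$, let $k_l(t)=\mu_l(t)^{1/2}$ and
\[
S_t(x)=-2\sum_{l=1}^N\sigma_l(t)\,c_l(t)\,\sin\bigl(2k_l(t)(x-t)\bigr).
\]

\begin{lemma}[Linearization]\label{lem:odd}
If $\|m\|_{C^4}\le\eta$, then $|V(t+y)-V(t-y)-S_t(t+y)|\lesssim\eta^2w^{-3}$ for all $t\in\R$ and $|y|\le2/w$.
\end{lemma}
\begin{proof}
Let $\Re\zeta=w$ and $z=-\zeta^2$, and write $\cL f=\int_0^\infty e^{-2\zeta y}f(y)\,dy$. Since $\|V\|_{C^1}\lesssim\eta$, an integration by parts gives $|\cL[V(x\pm\cdot)]|\lesssim\eta w^{-1}(1+|\zeta|)^{-1}$. As $\eta w^{-2}$ is small, the equations
\[
q_\pm(x)=\cL\bigl[(V-q_\pm^2)(x\pm\cdot)\bigr]
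\]
have, by contraction, solutions with $\|q_\pm\|_\infty\lesssim\eta w^{-1}(1+|\zeta|)^{-1}$. In particular $\|q_\pm\|_\infty\le w/2$. They satisfy $\mp q_\pm'+2\zeta q_\pm+q_\pm^2=V$. Hence $\psi_\pm=\exp\bigl(\mp\int(\zeta+q_\pm)\bigr)$ solves $-\psi''+V\psi=z\psi$ and decays at $\pm\infty$. Since $G$ is proportional to $\psi_+\psi_-$,
\[
g(t,z)=q_-(t)-q_+(t)=-\cL\bigl[V(t+\cdot)-V(t-\cdot)\bigr]+O\bigl(\eta^2w^{-3}(1+|\zeta|)^{-2}\bigr).
\]
On the other hand, $\cL[\sin(2k\,\cdot)]=k/(2(k^2+\zeta^2))$, so that \eqref{eq:id} gives $g(t,z)=-\cL[S_t(t+\cdot)]$. The bounded odd function $F(y)=V(t+y)-V(t-y)-S_t(t+y)$ therefore satisfies $|\cL F|\lesssim\eta^2w^{-3}(1+|\zeta|)^{-2}$ on the line $\Re\zeta=w$. Fourier inversion gives $|F(y)|\lesssim e^{2wy}\eta^2w^{-3}$ for $y>0$.
\end{proof}

We use the noncommutative Khintchine inequality \cite{LP86}. For $2\le p<\infty$, operators $T_l$ in the Schatten class $\mathfrak S_p$, and independent uniform signs $\sigma_l$, it states that
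\begin{equation}\label{eq:NCK}
\EE\Bigl\|\sum_l\sigma_lT_l\Bigr\|_{\mathfrak S_p}^p\le C_p\Bigl(\tr\bigl(\textstyle\sum_lT_l^*T_l\bigr)^{p/2}+\tr\bigl(\textstyle\sum_lT_lT_l^*\bigr)^{p/2}\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:profiles}]
Let $m_1,m_2,m_3$ be the profiles \eqref{eq:m} of three independent points of $\cT$. They have period $\Lambda$ and satisfy (a). By Lemma~\ref{lem:sup}, the event $\mathcal G$ that they satisfy (b) has probability tending to $1$. Fix $i\ne j$. In this proof $x\in\R^3$, and $V$, $S_t$, $\mu_l$, $\sigma_l$, $c_l$ refer to the $j$-th profile. Choose $L\in[1/w,2/w]$ with $\Lambda/L\in\N$, and tile $\R^3$ by cubes $Q$ of side $L$.

\emph{Step 1: localization.} Let $\chi_Q$ be translates of a cutoff equal to $1$ on $Q$, supported in the cube of twice the size, with $|\nabla\chi_Q|\lesssim w$ and $|\Delta\chi_Q|\lesssim w^2$. Then
\[
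\sum_Q\|A^{-1}\chi_Qu\|^2\lesssim\|u\|_{H^1}^2+w^{-2}\|(\Delta+1)u\|^2\lesssim\|A^{-1}u\|^2 .
\]
Writing $\langle\Phi_{ij}u,u'\rangle=\sum_Q\langle\Phi_{ij}\one_Q\chi_Qu,\chi_Qu'\rangle$, we deduce that
\begin{equation}\label{eq:loc}
\|A\Phi_{ij}A\|\lesssim\max_Q\|A\Phi_{ij}\one_QA\| .
\end{equation}
By periodicity, only $O(h^{-18})$ cubes need be considered.

\emph{Step 2: reduction to sums with independent signs.} Let $I_Q$ be the projection of $Q$ on the $x_j$-axis. On $\mathcal G$, for $x_j,t\in I_Q$, Lemma~\ref{lem:odd} gives
\[
V(x_j)=S_t(x_j)+V(2t-x_j)+O(\eta^2w^{-3}).
\]
We average over $t\in I_Q$. Since $V=m_j'+m_j^2$, the average of $V(2t-x_j)$ is $O(\eta w+\eta^2)$. As $\eta\le w^4$, we obtain $m_j'(x_j)=L^{-1}\int_{I_Q}S_t(x_j)\,dt+O(\eta w)$. Let $f=m_i(x_i)\one_Q$ if $\|m_i\|_\infty\le\eta$, and $f=0$ otherwise. Then, on $\mathcal G$,
\begin{equation}\label{eq:avg}
\|A\Phi_{ij}\one_QA\|\le\Upsilon_Q+C\eta^2w,\qquad\Upsilon_Q:=\frac1L\int_{I_Q}\|AfS_tA\|\,dt .
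\end{equation}

\emph{Step 3: the square function.} Fix $t$, and condition on $m_i$ and on $\mu(t)$. The signs $\sigma_l(t)$ are then independent and uniform. Up to constant factors, $AfS_tA$ is the sum of the two operators $\sum_l\sigma_lT_l$ given by
\[
T_l=c_l\,Af\,e_l\,A,\qquad e_l=e^{\pm2ik_l(x_j-t)} .
\]
The operator $e_l^*A^2e_l$ is the multiplier $A^2$ shifted by $2k_l$ along the $j$-th axis. On any line, $A^2$ is bounded by $1$, has integral $O(\sqrt w)$, and has at most four intervals of monotonicity. By \eqref{eq:adm}, the points $k_l$ are separated by a fixed multiple of $h$. Hence
\[
\sum_lc_l^2\,e_l^*A^2e_l\le C\,\bar c^{\,2}\,\frac{\sqrt w}h,\qquad\bar c:=\max_lc_l ,
\]
and the same holds with $e_l$ and $e_l^*$ exchanged. Since $f$ commutes with $e_l$ and $|f|\le\eta\one_Q$, both $\sum_lT_l^*T_l$ and $\sum_lT_lT_l^*$ are bounded above by
\[
C\,\eta^2\,\bar c^{\,2}\,\frac{\sqrt w}h\;A\one_QA .
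\]
We have $\|A\one_QA\|\le1$ and $\tr(A\one_QA)=(2\pi)^{-3}|Q|\int_{\R^3}A(k)^2dk\lesssim w^{-3}$. By Lemma~\ref{lem:mom} with $\delta'=\delta$, $\EE\,\bar c^{\,p}\lesssim Nh^{p(1-\delta)}=N(\eta h^{1/2})^p$. Inequality \eqref{eq:NCK} now gives, for every fixed $p\ge4$,
\[
\EE\|AfS_tA\|^p\lesssim Nw^{-3}\,(\eta^2w^{1/4})^p .
\]

\emph{Conclusion.} By Jensen's inequality, the same bound holds for $\EE\,\Upsilon_Q^p$. Therefore
\[
\PP\bigl(\max_Q\Upsilon_Q>\eta^2w^{1/5}\bigr)\lesssim h^{-18}Nw^{-3}\,w^{p/20},
\]
which tends to $0$ if $p$ is large enough. By \eqref{eq:loc} and \eqref{eq:avg}, properties (b) and (c) hold simultaneously for all $i\ne j$ with probability tending to $1$. In particular, they hold for some choice of the three profiles.
\end{proof}

\end{document}
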